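\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Sp{\mathbb{S}^2}
\def\eps{\varepsilon}
\def\mpar{m_{\parallel}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bib}[4]{\bibitem{#1}{\sc#2: }{\it#3. }{#4.}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\title[Ground states of planar chiral magnets]{Ground states of planar chiral magnets with uniaxial anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the energy of a two-dimensional chiral magnet, with Dzyaloshinskii--Moriya constant $\kappa$, anisotropy constant $Q$ and applied field $h$, among all periodic magnetizations. For $h=0$ and every $Q\ge0$ we determine the ground states: they are uniform when $\kappa\le2\sqrt Q/\pi$, and they are one-dimensional spirals when $\kappa>2\sqrt Q/\pi$. The spirals remain the only ground states under a weak field and for a moderate easy-plane anisotropy. For arbitrary $Q,h\ge0$ we show that a magnetization can have less energy than the one-dimensional states only if its topological degree is not zero.
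\end{abstract}

\maketitle

\section{Introduction}\label{sintro}

This paper is concerned with the ground states of the standard continuum model of a thin chiral magnet. The unknown is a map from the plane to the unit sphere, and its energy is the sum of the Dirichlet integral, of a first order term which favours rotation, and of a potential which accounts for anisotropy and applied field.

The states depending on a single variable were computed by Dzyaloshinskii \cite{Dz}; see also \cite{MS}, \cite{RSN}, \cite{RT}. The best of them is either constant or a periodic spiral, according to the size of the chiral term. Bogdanov, Yablonskii and Hubert \cite{BY}, \cite{BH} compared these states with lattices of skyrmions and obtained the phase diagram which is commonly used today. It predicts that skyrmion lattices win in a range of positive fields, while at zero or weak field the ground state is one-dimensional. This prediction rests on a comparison between a few families of candidates, and the problem is to prove it against all competitors.

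As far as we know, this had been done only for special potentials, where the energy is a sum of squares up to null Lagrangians. One case is the isotropic magnet without field. Another is the critically coupled model of \cite{DM} and \cite{BRS}, see also \cite{IS}. Away from these cases, the usual lower bounds, such as those in \cite{Me} and \cite{BMS}, require the chiral term to stay well below its conjectured critical value. Closer to that value there is a precise description of axisymmetric skyrmions \cite{KMV}. Periodic solutions of a related Ginzburg--Landau model are studied in \cite{LM}.

Here we prove the prediction at zero field for every easy-axis anisotropy, with the exact transition point, and we prove that the spiral phase persists for weak fields. The argument has three steps:
\begin{itemize}
\item[-] we subtract from the energy the divergence which calibrates the one-dimensional problem, and we are left with a term of indefinite sign, linear in the curvature of the domain walls;
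\item[-] we cancel this term by a weighted Jacobian, whose integral depends only on the degree and vanishes at zero field;
\item[-] we show that the degree is bounded by the remaining nonnegative part of the energy.
\end{itemize}
The second step expresses the fact that the total curvature of closed level lines is a topological quantity. The same fact underlies the method of interior parallels of Sz.-Nagy \cite{Na} and P\'olya \cite{Po}. The use of the unweighted Jacobian goes back to Belavin and Polyakov \cite{BP}, and for chiral magnets to \cite{Me}. The new ingredient is a weight adapted to the one-dimensional profile, together with the proof that its modulus never exceeds one.

The paper is arranged in the following way. Section \ref{spre} introduces the model and its one-dimensional states, and lists our results. Section \ref{scal} contains the decomposition of the energy, and Section \ref{sdeg} the estimate of the degree. The ground states are determined in Section \ref{smain} (Theorem \ref{theo.main}, Corollary \ref{coro.zero} and Theorem \ref{theo.weak}). Section \ref{sconc} describes the parts of the phase diagram that remain open.

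\section{Preliminaries}\label{spre}

We write a unit vector as $m=(\mpar,m_3)\in\Sp$, with $\mpar\in\R^2$, and we set $e_3=(0,0,1)$. Throughout, $\kappa>0$ and $Q,h\in\R$. The energy density is
\be\label{W}
W(m)=\frac12|\nabla m|^2+\kappa\big(m_3\dive\mpar-\mpar\cdot\nabla m_3\big)+V(m_3),
\ee
where
$$V(t)=\frac Q2(1-t^2)+h(1-t).$$
The anisotropy is of easy-axis type if $Q>0$ and of easy-plane type if $Q<0$. Rotating $\mpar$ by a right angle turns the chiral term into $\kappa\,m\cdot\curl m$, so our results apply to that model as well.

We denote by $\T$ an arbitrary flat two-dimensional torus and by $|\T|$ its area, and we identify maps on $\T$ with periodic maps on $\R^2$. For $m\in H^1(\T;\Sp)$ we set
$$E(m)=\int_\T W(m)\,dx,\qquad J(m)=m\cdot(\partial_1m\times\partial_2m),\qquad \deg m=\frac1{4\pi}\int_\T J(m)\,dx.$$
A {\it ground state} is a pair $(\T,m)$ minimizing $E(m)/|\T|$ among all tori and all maps. We use the following standard facts:
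\begin{itemize}
\item[-] $|J(m)|\le\frac12|\nabla m|^2$;
\item[-] smooth maps are dense in $H^1(\T;\Sp)$, and the same holds on a disc (see \cite{SU});
\item[-] for every continuous function $f$ on $\Sp$,
\be\label{degree}
\int_\T f(m)J(m)\,dx=\deg m\int_{\Sp}f .
\ee
\end{itemize}

We now describe the one-dimensional states. Let
$$\kappa_c=\frac1\pi\int_0^\pi\sqrt{2\big(V(\cos\theta)-\min\nolimits_{[-1,1]}V\big)}\,d\theta ,$$
so that $\kappa_c=2\sqrt{|Q|}/\pi$ when $h=0$. We define a number $\lambda$ and a function $w$ as follows.
\begin{itemize}
\item[-] In the {\it modulated regime} $\kappa>\kappa_c$ we set $w(\theta)=\sqrt{2(V(\cos\theta)-\lambda)}$, where $\lambda<\min_{[-1,1]}V$ is the unique number for which \eqref{mean} below holds.
\item[-] In the {\it uniform regime} $\kappa\le\kappa_c$, which we consider only for $Q,h\ge0$, we set $\lambda=0$ and $w(\theta)=(\kappa/\kappa_c)\sqrt{2V(\cos\theta)}$.
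\end{itemize}
In both cases $w$ is smooth on $[0,\pi]$ and positive on $(0,\pi)$, we have $w^2/2\le V(\cos\theta)-\lambda$, and
\be\label{mean}
\int_0^\pi w(\theta)\,d\theta=\pi\kappa .
\ee
In the modulated regime a {\it spiral} is a map of the form
\be\label{spiral}
m(x)=\big(\nu\sin\vartheta(x\cdot\nu),\ \cos\vartheta(x\cdot\nu)\big),\qquad\vartheta'=-w(\vartheta),
\ee
where $\nu\in\R^2$ is a constant unit vector. A spiral is periodic in the direction $\nu$, so it is defined on suitable tori, and it has degree zero. Its energy density is $\lambda+w^2-\kappa w$, whose mean value is $\lambda$ by \eqref{mean}.

We say that the parameters are {\it admissible} if either $Q,h\ge0$, or
\be\label{adm}
\kappa>\kappa_c\qquad\text{and}\qquad\min\{w(0)^2,w(\pi)^2\}+4Q\ge0 .
\ee
For fixed $\kappa$, condition \eqref{adm} holds in a neighbourhood of the segment
\be\label{segment}
\mathcal S=\big\{(Q,0)\ :\ -\kappa^2/4<Q<\pi^2\kappa^2/4\big\}.
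\ee
Indeed, $\kappa_c$ and $\lambda$ depend continuously on $(Q,h)$, and both inequalities in \eqref{adm} are strict on $\mathcal S$. For the second one this is clear if $Q\ge0$, while for $Q<0$ it follows from $w(0)=w(\pi)=\max w\ge\kappa$.

For comparison, we recall what is obtained by completing squares:
\begin{itemize}
\item[-] if $Q=h=0$, then
\begin{align*}
W(m)+\tfrac12\kappa^2+\det\nabla\mpar={}&\tfrac12(\dive\mpar+\kappa m_3)^2+\tfrac12(\curl\mpar)^2\\
&+\tfrac12|\nabla m_3-\kappa\mpar|^2,
\end{align*}
and the spirals are ground states;
\item[-] if $h=0$ and $Q>0$, writing the chiral energy as $-2\kappa\int\mpar\cdot\nabla m_3$ gives $E\ge0$ for $\kappa\le\sqrt Q/2$, whereas $\kappa_c=2\sqrt Q/\pi$;
\item[-] if $V(t)=\kappa^2(1-t)^2/2$, then $E(m)\ge4\pi\deg m$, see \cite{DM}, \cite{BRS}.
\end{itemize}
Our results are the following.
\begin{itemize}
\item[-] For $h=0$ and every $Q\ge0$ the least energy per unit area is $\lambda$. The ground states are the constants $\pm e_3$ if $\kappa\le2\sqrt Q/\pi$, and the spirals otherwise.
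\item[-] For all $Q,h\ge0$, every map of degree zero satisfies $E(m)\ge\lambda|\T|$.
\item[-] For all $(Q,h)$ in a neighbourhood of $\mathcal S$ the ground states are exactly the spirals, with no restriction on the degree.
\end{itemize}

\section{Decomposition of the energy}\label{scal}

In this section the parameters are admissible. Away from the poles we use spherical coordinates
$$m=(\nu\sin\theta,\cos\theta),\qquad\nu=(\cos\varphi,\sin\varphi),\qquad0<\theta<\pi,$$
and we write $a\wedge b=a_1b_2-a_2b_1$. We introduce the functions
\be\label{defs}
F(\theta)=\int_0^\theta w(t)\,dt-\kappa\theta,\qquad g(\theta)=F(\theta)+\kappa\sin\theta\cos\theta,\qquad\eta(\theta)=\frac{g(\theta)}{w(\theta)\sin\theta}.
\ee
By \eqref{mean} we have $F(0)=F(\pi)=0$, so $F/\sin\theta$ is smooth on $[0,\pi]$. Hence
$$X(m)=F(\theta)\,\nu=\frac{F(\theta)}{\sin\theta}\,\mpar$$
is a $C^1$ map from $\Sp$ to $\R^2$. Since $g'=w-2\kappa\sin^2\theta$ and $g(0)=g(\pi)=0$, the function $\eta$ extends continuously to $\Sp$. Its value at the north pole is $1$ if $w(0)>0$, and is $1/2$ if $w(0)=0$, in which case the zero is simple. At the south pole the corresponding values are $-1$ and $-1/2$. We denote its mean value on $\Sp$ by
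\be\label{etabar}
\bar\eta=\frac12\int_0^\pi\frac{g(\theta)}{w(\theta)}\,d\theta .
\ee
When $h=0$ we have $w(\pi-\theta)=w(\theta)$ and $g(\pi-\theta)=-g(\theta)$, so that
\be\label{odd}
\bar\eta=0\qquad\text{if }h=0 .
\ee
Finally we define the remainder
\be\label{R}
R(m)=W(m)-\lambda+\dive X(m)+\eta(m)J(m).
\ee
It is a polynomial of degree two in $\nabla m$, whose coefficients are continuous functions of $m$. By \eqref{degree}, every $m\in H^1(\T;\Sp)$ satisfies
\be\label{identity}
E(m)=\lambda|\T|-4\pi\bar\eta\deg m+\int_\T R(m)\,dx .
\ee

\begin{lemm}\label{lemm.dec}
Let $m$ be an $H^1_{loc}$ map with values in $\Sp$, and set
$$A=\nabla\theta+w(\theta)\nu,\qquad B=\sin\theta\,\nabla\varphi .$$
Almost everywhere on $\{0<\theta<\pi\}$ we have
\be\label{squares}
R(m)=\frac12|A|^2+\frac12|B|^2+\eta\,A\wedge B+\Big(V(m_3)-\lambda-\frac{w^2}2\Big).
\ee
Almost everywhere on $\{m=\pm e_3\}$ we have $R(m)=V(m_3)-\lambda$.
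\end{lemm}

\begin{proof}
The last assertion holds because $\nabla m=0$ almost everywhere on a level set of $m$. Away from the poles we have
$$|\nabla m|^2=|\nabla\theta|^2+|B|^2,\qquad J(m)=\nabla\theta\wedge B,\qquad\sin\theta\,\dive\nu=\nu\wedge B,$$
and
\begin{align*}
m_3\dive\mpar-\mpar\cdot\nabla m_3&=\nu\cdot\nabla\theta+\sin\theta\cos\theta\,\dive\nu,\\
\dive X(m)&=(w-\kappa)\,\nu\cdot\nabla\theta+F\dive\nu .
\end{align*}
Therefore
$$W(m)+\dive X(m)=\frac12|A|^2-\frac{w^2}2+\frac12|B|^2+g\dive\nu+V(m_3).$$
By the definition of $\eta$ we have $g\dive\nu=\eta\,(w\nu)\wedge B$. Adding $\eta J(m)=\eta\,\nabla\theta\wedge B$ to this term gives $\eta\,A\wedge B$, and \eqref{squares} follows.
\end{proof}

The sign of $R$ depends on the size of the weight, which we estimate next.

\begin{lemm}\label{lemm.eta}
We have $|\eta(\theta)|<1$ for every $\theta\in(0,\pi)$.
\end{lemm}

\begin{proof}
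We first check that
\be\label{mono}
\frac{w(\theta)}{\sin(\theta/2)}\ \text{ is nonincreasing,}\qquad\frac{w(\theta)}{\cos(\theta/2)}\ \text{ is nondecreasing.}
\ee
In terms of $u=\sin^2(\theta/2)$ we can write
$$w^2=a(1-u)+bu+4q\,u(1-u),\qquad a=w(0)^2,\quad b=w(\pi)^2,$$
with $q=Q$ in the modulated regime and $q=(\kappa/\kappa_c)^2Q$ in the uniform one. Admissibility gives $a+4q\ge0$ and $b+4q\ge0$. The derivative of $w^2/u$ with respect to $u$ is $-a/u^2-4q\le-a-4q\le0$. This proves the first half of \eqref{mono}, and the second half is symmetric.

Now fix $\theta\in(0,\pi)$ and put
$$s=\sin(\theta/2),\qquad c=\cos(\theta/2),\qquad p=w(\theta)/s,\qquad I=\int_0^\theta w(t)\,dt .$$
By \eqref{mono} we have $w(t)\ge p\sin(t/2)$ for $t\le\theta$, and the opposite inequality for $t\ge\theta$. Integrating and using \eqref{mean}, we find
$$I\ge2p(1-c),\qquad\pi\kappa-I\le2pc .$$
These inequalities give $cI\ge(1-c)(\pi\kappa-I)$, that is $I\ge(1-c)\pi\kappa$. They also give
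$$w(\theta)\sin\theta=2ps^2c\ge s^2(\pi\kappa-I).$$
Consequently $I+w(\theta)\sin\theta\ge s^2\pi\kappa+c^2I\ge\pi\kappa(1-c^3)$, and so
$$g(\theta)+w(\theta)\sin\theta\ge\kappa D(\theta),\qquad D(\theta):=\pi(1-c^3)-\theta+\sin\theta\cos\theta .$$
The function $D$ vanishes at $0$ and at $\pi$. Its derivative $D'=c^2s\,(3\pi/2-8s)$ is first positive and then negative. Hence $D>0$ in $(0,\pi)$, which proves $\eta>-1$.

Replacing $w(\theta)$ by $w(\pi-\theta)$ preserves \eqref{mean} and \eqref{mono}, and turns $\eta(\theta)$ into $-\eta(\pi-\theta)$. This gives $\eta<1$.
\end{proof}

Since $|A\wedge B|\le\frac12(|A|^2+|B|^2)$, the two lemmas show that
\be\label{Rpos}
R(m)\ge0\qquad\text{almost everywhere,}
\ee
and that $R(m)=0$ forces $A=B=0$ away from the poles.

\begin{rem}
For $Q=h=0$ we find $w=\kappa$ and $\eta=m_3$. For $V(t)=\kappa^2(1-t)^2/2$, the choice $w=\kappa(1-\cos\theta)$ in \eqref{defs} gives $\eta\equiv-1$. Thus \eqref{squares} extends the first and the third of the formulas recalled in Section \ref{spre}.
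\end{rem}

\begin{lemm}\label{lemm.rig}
Assume $\kappa>\kappa_c$, let $U\subset\R^2$ be open and connected, and let $m\in H^1_{loc}(U;\Sp)$. Then $R(m)=0$ almost everywhere in $U$ if and only if $m$ is the restriction of a spiral.
\end{lemm}

\begin{proof}
In this regime the last term of \eqref{squares} vanishes, and spirals satisfy $A=B=0$. This proves one implication.

Conversely, assume $R(m)=0$. Since $V-\lambda>0$, Lemma \ref{lemm.dec} shows that the set $\{m=\pm e_3\}$ is negligible. Thus $A=B=0$ almost everywhere, and
$$|\nabla m|=w,\qquad\nabla m_3=w\,\mpar,\qquad\dive\mpar=-w\,m_3 .$$
In particular $m$ is locally Lipschitz. On a small disc where $0<\theta<\pi$, the vector $\nu$ is constant and $\nabla\theta=-w(\theta)\nu$. Hence $m$ coincides on this disc with a spiral $\bar m$.

Define
$$\psi=\int_0^{m_3}\frac{dt}{\sqrt{2(V(t)-\lambda)}},$$
and define $\bar\psi$ from $\bar m$ in the same way. Then $\nabla\psi=\mpar$, and $\Delta\psi=-wm_3$ is a Lipschitz function of $\psi$. The same equations hold for $\bar\psi$. The difference $v=\psi-\bar\psi\in W^{2,\infty}_{loc}(U)$ therefore satisfies $|\Delta v|\le C|v|$ and vanishes on a disc. By Carleman's unique continuation theorem \cite{Ca}, such a function vanishes in the whole connected set $U$. Since $\psi$ determines both $m_3$ and $\mpar$, we conclude that $m=\bar m$.
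\end{proof}

\section{Control of the degree}\label{sdeg}

In this section we fix $\kappa$ and a point $p_0=(Q_0,0)$ of the segment \eqref{segment}. We let $p=(Q,h)$ vary in a small neighbourhood of $p_0$, where \eqref{adm} holds, and we indicate the dependence on $p$ by a subscript. By $C$ we denote constants depending only on $\kappa$ and $p_0$, and by $B_r(x)$ the disc of centre $x$ and radius $r$, with $B_r=B_r(0)$.

In the modulated regime $w$ is a smooth, positive, even and $2\pi$-periodic function, while $F$ and $g$ are odd and $2\pi$-periodic. Hence $X_p$ and $\eta_p$ are smooth on $\Sp$ and depend smoothly on $p$. By \eqref{odd} we have $\bar\eta_p\to0$ as $p\to p_0$, and we may assume $|\bar\eta_p|\le1/2$. If $\omega$ denotes the area form of $\Sp$, then
$$\eta_p\,\omega=\bar\eta_p\,\omega+d\beta_p,\qquad\beta_p=\Big(\int_0^\theta\big(\eta_p(t)-\bar\eta_p\big)\sin t\,dt\Big)\,d\varphi .$$
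The coefficient of $d\varphi$ is even, $2\pi$-periodic, and zero at $0$ and $\pi$, so $\beta_p$ is a smooth $1$-form on $\Sp$.

Let $\zeta$ be a smooth function with compact support in a disc on which $m$ is of class $H^1$. We multiply \eqref{R} by $\zeta^2$ and integrate by parts the term containing $d\beta_p$. This gives
\be\label{cutoff}
\int\zeta^2R_p(m)\,dx=\int\zeta^2\Big(\frac12|\nabla m|^2+\bar\eta_pJ(m)\Big)dx+L_p(m),
\ee
where
$$L_p(m)=\int\zeta\,\big(a_p(x,m):\nabla m+b_p(x,m)\big)\,dx .$$
The coefficients $a_p$ and $b_p$ depend on $\zeta$, and are bounded and continuous in $(p,x,m)$.

\begin{lemm}\label{lemm.loc}
The following properties hold for $m\in H^1(B_4;\Sp)$.
\begin{enumerate}
\item[(i)] $\displaystyle\int_{B_3}|\nabla m|^2dx\le C\Big(1+\int_{B_4}R_p(m)\,dx\Big)$.
\item[(ii)] For every $\delta>0$ there exists $\gamma>0$ such that, if $|p-p_0|\le\gamma$ and $\int_{B_4}R_p(m)\,dx\le\gamma$, then $\|m-\bar m\|_{H^1(B_2)}\le\delta$ for some spiral $\bar m$ with parameters $p_0$.
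\end{enumerate}
\end{lemm}

\begin{proof}
For (i), take $0\le\zeta\le1$ supported in $B_4$ and equal to $1$ on $B_3$. Then \eqref{cutoff} and \eqref{Rpos} give
$$\frac14\|\zeta\nabla m\|_{L^2}^2\le\int_{B_4}R_p(m)\,dx+C\big(1+\|\zeta\nabla m\|_{L^2}\big),$$
and the estimate follows.

For (ii), let $p_k\to p_0$ and $\int_{B_4}R_{p_k}(m_k)\,dx\to0$. It is enough to show that a subsequence of $(m_k)$ converges in $H^1(B_2)$ to a spiral with parameters $p_0$. By (i) we may assume that $m_k\to m$ weakly in $H^1(B_3)$ and almost everywhere. Take $0\le\zeta\le1$ supported in $B_3$ and equal to $1$ on $B_2$. Since $L_p$ is affine in the gradient, we have $L_{p_k}(m_k)\to L_{p_0}(m)$. We apply \eqref{cutoff} first to $m_k$ and then to $m$. As $\bar\eta_{p_k}\to\bar\eta_{p_0}=0$, we obtain
$$\lim_{k\to\infty}\frac12\int\zeta^2|\nabla m_k|^2dx=-L_{p_0}(m)=\frac12\int\zeta^2|\nabla m|^2dx-\int\zeta^2R_{p_0}(m)\,dx .$$
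By weak lower semicontinuity of the norm and by \eqref{Rpos}, the last integral is zero and $\zeta\nabla m_k\to\zeta\nabla m$ strongly in $L^2$. By Lemma \ref{lemm.rig}, $m$ is a spiral on $B_2$.
\end{proof}

A bent spiral has a Jacobian of first order in its curvature, while its remainder is of second order. The next estimate therefore cannot hold pointwise. It holds after integration, because the spirals are parametrized by a non-orientable surface. To compare the degree of a map with that of its mollification we follow an argument of Bourgain, Brezis and Mironescu \cite{BBM}.

\begin{theo}\label{theo.deg}
There exist $\gamma>0$ and $C$ such that, if $|p-p_0|\le\gamma$, then for every torus $\T$ and every $m\in H^1(\T;\Sp)$
\be\label{degbound}
|\deg m|\le C\int_\T R_p(m)\,dx .
\ee
\end{theo}

\begin{proof}
By density we may assume that $m$ is smooth. We set $\mathcal R=\int_\T R_p(m)\,dx$.

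{\it Step 1: the surface of spirals.} Let $K\subset\R^3\times\R^{3\times2}$ be the set of all values $(\bar m(x),\nabla\bar m(x))$ taken by the spirals with parameters $p_0$. By \eqref{spiral}, $K$ is the image of the map
$$(\vartheta,\varphi)\mapsto\Big((\nu\sin\vartheta,\cos\vartheta),\ -w(\vartheta)\,(\nu\cos\vartheta,-\sin\vartheta)\otimes\nu\Big),\qquad\nu=(\cos\varphi,\sin\varphi),$$
defined on $(\R/2\pi\mathbb Z)^2$. Since $w>0$, the second component determines the line $\R\nu$ in a smooth way. Once $\nu$ is chosen, the first component determines $\vartheta$. So this map is an immersion, and it identifies exactly the points $(\vartheta,\varphi)$ and $(-\vartheta,\varphi+\pi)$. Hence $K$ is an embedded Klein bottle. Its second de Rham cohomology group is trivial, and the same is true for a tubular neighbourhood of $K$.

Let $\sigma$ be a smooth $2$-form on $\R^3$ which, for $|y|\ge1/2$, is the pull-back of $\omega$ under $y\mapsto y/|y|$. Then $d\sigma$ is supported in $\{|y|\le1/2\}$. We regard $\sigma$ also as a form on $\R^3\times\R^{3\times2}$. It is closed near $K$, hence exact near $K$. Thus there are a smooth compactly supported $1$-form $\tau$ and a number $d_0>0$ such that
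\be\label{exact}
\sigma=d\tau\qquad\text{at all points within distance $d_0$ of }K .
\ee

{\it Step 2: good and bad points.} Let $\rho\ge0$ be a smooth mollifier supported in $B_1$, and set $u(x,s)=m*\rho_s(x)$ for $0<s\le1$. Let $M(x)$ be the supremum of the averages of $|\nabla m|$ on the discs $B_s(x)$ with $s\le1$. Since $|m|=1$, we have the standard estimates
\be\label{moll}
\begin{gathered}
|\nabla_{x,s}u|\le\frac Cs,\qquad|u(x,s)-m(x)|\le CsM(x),\\
1-|u(x,s)|\le C\|\nabla m\|_{L^2(B_s(x))},
\end{gathered}
\ee
the last one being a consequence of the Poincar\'e inequality. For $\eps\in(0,1)$ we put
$$\Xi(x)=\big(u(x,\eps),\nabla_xu(x,\eps)\big).$$

Suppose that $m$ is at distance at most $\delta$ in $H^1(B_2(x))$ from a spiral with parameters $p_0$. These spirals have uniformly bounded first and second derivatives. Hence $1-|u(x,s)|\le C(\eps+\delta)$ for $s\le\eps$, and the distance of $\Xi(x)$ from $K$ is at most $C(\eps+\delta/\eps)$. We choose first $\eps$ and then $\delta$, depending only on $\kappa$ and $p_0$, so that these bounds imply
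\be\label{good}
|u(x,s)|>\frac12\quad\text{for all }s\le\eps,\qquad\operatorname{dist}(\Xi(x),K)<d_0 .
\ee
Let $\gamma$ be the number given by Lemma \ref{lemm.loc}(ii) for this $\delta$, and define
$$r_j(x)=\int_{B_j(x)}R_p(m)\,dy,\qquad\mathcal B_j=\{x\in\T\ :\ r_j(x)>\gamma\}\qquad(j=4,5),$$
where the discs are taken in $\R^2$. Then \eqref{good} holds for every $x\notin\mathcal B_4$. By Fubini's theorem $\int_\T r_j\,dx=\pi j^2\mathcal R$, and so
\be\label{bad}
|\mathcal B_4|\le|\mathcal B_5|\le C\mathcal R .
\ee

{\it Step 3: the degree of the mollified map.} By Stokes' theorem $\int_\T\Xi^*d\tau=0$, and therefore
$$\int_\T u(\cdot,\eps)^*\sigma=\int_\T\Xi^*(\sigma-d\tau).$$
By \eqref{exact} and \eqref{good}, the last integrand vanishes outside $\mathcal B_4$. It is bounded by a constant everywhere, because $|m|=1$ and $\eps$ is fixed. Using \eqref{bad} we get
\be\label{first}
\Big|\int_\T u(\cdot,\eps)^*\sigma\Big|\le C\mathcal R .
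\ee

{\it Step 4: removing the mollification.} We apply Stokes' theorem to $u^*\sigma$ on $\T\times[0,\eps]$. The form $u^*d\sigma$ vanishes unless $|u(x,s)|\le1/2$. By \eqref{good} and \eqref{moll}, this can happen only if $x\in\mathcal B_4$ and $CsM(x)\ge1/2$. Hence
\be\label{second}
\Big|4\pi\deg m-\int_\T u(\cdot,\eps)^*\sigma\Big|\le C\int_{\mathcal B_4}\int_{1/(2CM(x))}^\infty\frac{ds}{s^3}\,dx\le C\int_{\mathcal B_4}M^2dx .
\ee
The Hardy--Littlewood maximal inequality and Lemma \ref{lemm.loc}(i) give, for every $y$,
$$\int_{B_1(y)}M^2dx\le C\int_{B_2(y)}|\nabla m|^2dx\le C\big(1+r_4(y)\big).$$
If $x\in\mathcal B_4$, then every $y\in B_1(x)$ belongs to $\mathcal B_5$. Integrating the last inequality over $y\in\mathcal B_5$ and using \eqref{bad}, we obtain
$$\pi\int_{\mathcal B_4}M^2dx\le C\int_{\mathcal B_5}\big(1+r_4(y)\big)\,dy\le C\mathcal R .$$
Together with \eqref{first} and \eqref{second}, this proves \eqref{degbound}.
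\end{proof}

\section{One-dimensionality of the ground states}\label{smain}

We begin with the lower bound which holds for all admissible parameters, and in particular for all $Q,h\ge0$.

\begin{theo}\label{theo.main}
Let the parameters be admissible and let $\bar\eta$ be given by \eqref{etabar}. For every torus $\T$ and every $m\in H^1(\T;\Sp)$ we have
\be\label{mainineq}
E(m)\ge\lambda|\T|-4\pi\bar\eta\deg m .
\ee
If $\kappa>\kappa_c$, equality holds exactly for the spirals defined on $\T$. If $\kappa\le\kappa_c$, it holds exactly for the constant maps with $V(m_3)=0$.
\end{theo}

\begin{proof}
The inequality follows from \eqref{identity} and \eqref{Rpos}, and equality means that $R(m)=0$ almost everywhere. When $\kappa>\kappa_c$ we conclude by Lemma \ref{lemm.rig}.

Let $\kappa\le\kappa_c$. Constant maps with $V(m_3)=0$ clearly give equality. Conversely, assume $R(m)=0$. Then $A=B=0$ away from the poles, so $|\nabla m|\le\max w$ and $m$ is Lipschitz. Suppose that $0<\theta(x)<\pi$ at some $x\in\R^2$. On the connected component of $\{0<\theta<\pi\}$ containing $x$, the vector $\nu$ is constant and $\nabla\theta=-w(\theta)\nu$. Now $w$ is Lipschitz and $w(0)=0$. Hence the half-line $\{x+t\nu:t\ge0\}$ stays in this component, and $\theta$ decreases to $0$ along it. This is impossible, because on the torus the half-line returns arbitrarily close to $x$ for arbitrarily large $t$. Thus $m$ is one of the constants $\pm e_3$, and $V(m_3)=R(m)=0$.
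\end{proof}

In particular, a map can have less energy than the one-dimensional states only if $\bar\eta\deg m>0$. At zero field this never happens, by \eqref{odd}, and we obtain the following description.

\begin{coro}\label{coro.zero}
Let $h=0$ and $Q>-\kappa^2/4$. Then $E(m)\ge\lambda|\T|$ for every torus $\T$ and every $m\in H^1(\T;\Sp)$. Moreover:
\begin{enumerate}
\item[(i)] if $Q\ge\pi^2\kappa^2/4$, then $\lambda=0$ and the ground states are the constants $\pm e_3$;
\item[(ii)] if $Q<\pi^2\kappa^2/4$, then $\lambda$ is determined by
$$\int_0^\pi\sqrt{Q\sin^2\theta-2\lambda}\,d\theta=\pi\kappa ,$$
and the ground states are the spirals \eqref{spiral}.
\end{enumerate}
\end{coro}

The same threshold governs localized perturbations of the uniform state. We denote by $\mathcal M$ the class of maps $m\in H^1_{loc}(\R^2;\Sp)$ which are equal to $e_3$ outside a compact set. Their energy and their degree are defined by integrating over $\R^2$.

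\begin{coro}\label{coro.plane}
Let $Q,h\ge0$.
\begin{enumerate}
\item[(i)] Let $\kappa\le\kappa_c$ and $m\in\mathcal M$. If $h=0$, or if $\deg m=0$, then
$$E(m)\ge\Big(1-\frac\kappa{\kappa_c}\Big)\int_{\R^2}\Big(\frac12|\nabla m|^2+V(m_3)\Big)dx\ge4\pi\Big(1-\frac\kappa{\kappa_c}\Big)|\deg m| .$$
\item[(ii)] If $\kappa>\kappa_c$, then $E$ is not bounded from below on the maps of degree zero in $\mathcal M$.
\end{enumerate}
\end{coro}

\begin{proof}
A map in $\mathcal M$ can be regarded as a map on a large torus. Theorem \ref{theo.main} then gives $E(m)\ge0$ when $\kappa=\kappa_c$. Since $E(m)$ is an affine function of $\kappa$, the first inequality in (i) follows. The second one follows from $|J(m)|\le\frac12|\nabla m|^2$.

For (ii), let $\bar m$ be a spiral. Its energy in $B_r$ is $\lambda\pi r^2+O(r)$, with $\lambda<0$. Its values lie on a great circle $\Gamma$ through $e_3$. Let $H:\Gamma\times[0,1]\to\Sp$ be a Lipschitz homotopy from the inclusion of $\Gamma$ to the constant $e_3$, with values in a closed hemisphere bounded by $\Gamma$. We define $m=\bar m$ in $B_r$, $m(x)=H(\bar m(x),|x|-r)$ in $B_{r+1}\setminus B_r$, and $m=e_3$ elsewhere. Then $\deg m=0$ and $E(m)=\lambda\pi r^2+O(r)$, which tends to $-\infty$ as $r\to\infty$.
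\end{proof}

Our last result removes the restriction on the degree for weak fields. It shows that the spiral phase occupies an open region of the phase diagram.

\begin{theo}\label{theo.weak}
Let $\kappa>0$ and $-\kappa^2/4<Q_0<\pi^2\kappa^2/4$. There exists $\gamma_0>0$ such that, whenever $|Q-Q_0|+|h|\le\gamma_0$, we have
$$E(m)\ge\lambda|\T|$$
for every torus $\T$ and every $m\in H^1(\T;\Sp)$. Equality holds if and only if $m$ is a spiral.
\end{theo}

\begin{proof}
Let $p_0=(Q_0,0)$, and let $\gamma$ and $C$ be given by Theorem \ref{theo.deg}. Since $\bar\eta_p\to0$ as $p\to p_0$, we can choose $\gamma_0\le\gamma$ so that the parameters satisfy \eqref{adm} and $4\pi C|\bar\eta_p|\le1/2$. Then \eqref{identity} and \eqref{degbound} give
$$E(m)-\lambda|\T|\ge\big(1-4\pi C|\bar\eta_p|\big)\int_\T R_p(m)\,dx\ge\frac12\int_\T R_p(m)\,dx .$$
The conclusion follows from \eqref{Rpos} and Lemma \ref{lemm.rig}.
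\end{proof}

\section{Conclusions}\label{sconc}

At zero field and for every easy-axis anisotropy, the ground states of the planar model are those of the one-dimensional model, and the transition takes place exactly at $\kappa=2\sqrt Q/\pi$. The spirals are also the only ground states for weak fields. For stronger fields, a competitor of lower energy must have nonzero degree, as the skyrmion lattices of \cite{BH} do.

The rest of the phase diagram is not settled here. The field allowed in Theorem \ref{theo.weak} comes from a compactness argument and is not explicit, so we do not locate the transition from spirals to skyrmion lattices. For the same reason we do not prove, without a restriction on the degree, that the curve $\kappa=\kappa_c$ is the exact phase boundary for small $h>0$. This would require a version of Theorem \ref{theo.deg} with explicit dependence on the period of the spirals.

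Finally, some restriction on the easy-plane anisotropy is needed in our method. For $h=0$, $Q<0$ and $\kappa$ slightly larger than $\kappa_c$, the weight $\eta$ exceeds $1$ near the north pole, and the remainder is no longer nonnegative pointwise. We do not know whether the ground states are one-dimensional in that range.

\end{document}
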